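# Absolute continuity and Khintchine's theorem without transversality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a non-degenerate analytic family of iterated function systems on the line, linear or not. We prove that an ergodic measure whose entropy exceeds its Lyapunov exponent projects to an absolutely continuous measure for almost every parameter. We also prove a Khintchine theorem for these families. For Bernoulli convolutions it holds for almost every parameter in the whole interval $(1/2,1)$. The same principle shows that, at every small disorder, the density of states of the Anderson–Bernoulli model is absolutely continuous outside small windows at the band centre and the band edges.

## 1. Results

### 1.1. Absolute continuity

Let $U\subset\mathbb R^d$ be open and connected, $K$ a compact interval and $\mathcal A$ a finite alphabet. For $i\in\mathcal A$ let $\varphi_{i,t}(x)$ be real-analytic in $(t,x)$ near $U\times K$, with
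$$\varphi_{i,t}(K)\subset \operatorname{int}K,\qquad 0<|\varphi_{i,t}'|<1\ \text{ on }K .$$
Our results are local in $t$, so it is enough to choose $K$ locally.

Write $\varphi_{a,t}$ for the composition along a word $a$. Put $\Sigma=\mathcal A^{\mathbb N}$ and $\pi_t(\omega)=\lim_n\varphi_{\omega|n,t}(x)$. The attractor is $\pi_t(\Sigma)$. As in [Ho, SS], the family is *non-degenerate* if $t\mapsto\pi_t(\omega)-\pi_t(\omega')$ is not identically zero whenever $\omega\ne\omega'$.

For example, every analytic system $\{g_i\}$ belongs to the non-degenerate family $\{(1-t)a_i+tg_i\}$, where the $a_i\in\operatorname{int}K$ are distinct.

Let $m$ be an ergodic probability measure for the shift $T$, with entropy $h$. Set
$$\nu_t=(\pi_t)_*m,\qquad \chi(t)=-\int\log|\varphi'_{\omega_1,t}(\pi_tT\omega)|\,dm,\qquad U_+=\{t:h>\chi(t)\}.$$

**Theorem A.** *In a non-degenerate family, $\nu_t$ is absolutely continuous for Lebesgue almost every $t\in U_+$. Consequently, the attractor has positive Lebesgue measure for almost every $t$ at which its similarity dimension (the zero of the pressure) exceeds $1$.*

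The threshold is sharp, since $\nu_t$ is singular when $h<\chi(t)$.

This conclusion was known under *transversality*, which forbids double zeros of $t\mapsto\pi_t(\omega)-\pi_t(\omega')$ [So, SSU, BSSS]. Without transversality, the best results at this threshold that I know concern linear maps and Bernoulli measures.

- Shmerkin and Solomyak [SS] treat non-degenerate families in which all maps have the same ratio.
- Saglietti, Shmerkin and Solomyak [SSS] fix the translations and let all ratios vary independently.
- Käenmäki and Orponen [KO] fix the ratios and vary the translations. They note that the case of parameter-dependent ratios remains open.

The exceptional sets in [SS, KO] have dimension zero, which we do not claim. The explicit examples in [KK1] need Diophantine separation and a large ratio $h/\chi$. The dimension theorems [Ho, Ra] and the recent proofs of the exact overlaps conjecture [OA, KK2] do not give absolute continuity.

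### 1.2. Khintchine's theorem

Following Baker [Ba], suppose that $m$ is *slowly decaying*: there is $c_0\in(0,1)$ such that $m[ai]\ge c_0m[a]$ for all non-empty words $a$ and letters $i$ with $m[ai]>0$. Let
$$L_n=\{a:0<m[a]\le c_0^n<m[a^-]\},$$
where $a^-$ is $a$ without its last letter. Fix $\zeta\in\Sigma$. For $\psi:\mathbb N\to[0,1]$, let $W_t(\psi)$ be the set of $x$ such that, for infinitely many $n$,
$$|x-\varphi_{a,t}(\pi_t\zeta)|\le\psi(n)\,m[a]\quad\text{for some }a\in L_n .$$
This set is Lebesgue null if $\sum\psi(n)<\infty$.

Baker's class $H$ consists of those $\psi$ for which there is $\varepsilon>0$ such that $\sum_{n\in B}\psi(n)=\infty$ for every $B\subset\mathbb N$ of upper density greater than $1-\varepsilon$.

**Theorem B.** *Let the family be non-degenerate, and let $m$ be ergodic and slowly decaying.*

1. *If $\sum\psi(n)=\infty$, then $\nu_t(W_t(\psi))=1$ for almost every $t\in U_+$. In particular $W_t(\psi)$ has positive Lebesgue measure.*
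2. *One null set of parameters serves for all $\psi\in H$.*
3. *If $m$ is Bernoulli with positive weights, then in (1) and (2) the set $W_t(\psi)$ contains Lebesgue almost every point of the attractor.*

**Corollary.** *Let $\sum\psi(n)=\infty$. For almost every $\lambda\in(1/2,1)$ and almost every $x\in[-\frac1{1-\lambda},\frac1{1-\lambda}]$, the inequality*
$$\Big|x-\sum_{j=0}^{n-1}\pm\lambda^j\Big|\le\psi(n)2^{-n}$$
*has a solution for infinitely many $n$.*

Baker obtained such results by transversality. For Bernoulli convolutions his theorem is therefore confined to $\lambda<0.668$, as is the spacing estimate of Benjamini and Solomyak [BS]. He conjectured a Khintchine theorem for general families [Ba, Conjecture 10.1]. Theorem B provides one on the line. His formulation also includes higher dimensions, and uniformity over all base points and a larger class of functions; we do not prove these.

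### 1.3. The Anderson–Bernoulli model

Let $(H_\lambda w)_n=w_{n+1}+w_{n-1}+\lambda V_nw_n$ on $\ell^2(\mathbb Z)$, where the $V_n$ are i.i.d. and bounded, with mean $0$ and variance $1$. The main case is $V_n=\pm1$. The density of states $dN$ is the expected spectral measure of the basis vector $e_0$. The Furstenberg measure at energy $E$ is the stationary measure of the random maps $x\mapsto(\lambda V-E-x)^{-1}$.

**Theorem C.** *For every $1\le q<\infty$ there is $C_*=C_*(q,\|V\|_\infty)$ such that, for every $\lambda>0$, the measure $dN$ is absolutely continuous on*
$$I_\lambda=\{E:\ C_*\lambda^2<|E|<2-C_*\lambda^{4/3}\},$$
*with density in $L^q(I_\lambda)$. The Furstenberg measure has an $L^2$ density for almost every $E\in I_\lambda$.*

For Bernoulli potentials $dN$ is singular at large $\lambda$ [MM]. At small $\lambda$ it is expected to have a density, indeed an increasingly smooth one [Bo3]. Bourgain [Bo2] proved this away from the band edges for a special class of algebraic $\lambda$. For general small $\lambda$, the best result I know is Hölder continuity with exponent tending to $1$ [Bo1, HV]. Theorem C needs no arithmetic assumption.

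### 1.4. Method and notation

Transversality says that two points at the same position move at different speeds. We use only a statistical substitute: apart from a small part of the measure, the pair (position, velocity) gives mass at most $\delta^{1+c}$ to each $\delta\times\delta^{1/3}$ rectangle. Asking for transversality only for most pairs is an idea of Tsujii [Ts].

For Theorems A and B we deduce this bound from the restricted projection theorem of Gan, Guo and Wang [GGW], applied to Taylor polynomials. (Jeon and Oh [JO] recently proved an absolute continuity version of that theorem for linear projections of $\mathbb R^n$. We do not use it.) For Theorem C we deduce the bound from an explicit supermartingale.

We write $\|\cdot\|_J$ for the supremum norm on $J$, $|\cdot|$ for Lebesgue measure and $\|\mu\|$ for total mass. Rectangles are parallel to the axes.

## 2. An averaging lemma

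Fix a real even Schwartz function $\Phi$ with $\widehat\Phi$ supported in $\frac12\le|\xi|\le2$ and $\sum_{j\in\mathbb Z}\widehat\Phi(2^j\xi)=1$ for $\xi\neq0$. Put $\Delta_\delta\nu=\delta^{-1}\Phi(\cdot/\delta)*\nu$.

A finite measure $\nu$ is absolutely continuous if $\sum_\delta\|\Delta_\delta\nu\|_1<\infty$, where the sum is over dyadic $\delta\le1$. Also $\|\Delta_\delta\nu\|_1\lesssim\|\nu\|$, and moving each point of $\nu$ by at most $u$ changes $\Delta_\delta\nu$ by $O(\|\nu\|u/\delta)$ in $L^1$.

The next lemma is a local form of Kaufman's argument [Ka].

**Lemma 2.1.** *Let $\Gamma$ be a measure on $\mathbb R^2$ of mass at most $1$ that gives mass at most $A\delta$ to every $\delta\times\delta^{1/3}$ rectangle. Let $\Gamma_\tau$ be its image under $(x,v)\mapsto x+\tau v$, and let $\ell=\delta^{2/3}$. Then*
$$\int_{-\ell}^{\ell}\|\Delta_\delta\Gamma_\tau\|_2^2\,d\tau\lesssim A\ell .$$

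*Proof.* Take a Schwartz function $w\ge0$ with $w\ge1$ on $[-1,1]$ and $\widehat w$ supported in $[-1,1]$. By Plancherel,
$$\int w(\tau/\ell)\|\Delta_\delta\Gamma_\tau\|_2^2\,d\tau=\iint \mathcal K(x-x',v-v')\,d\Gamma\, d\Gamma,$$
where
$$\mathcal K(x,v)=\ell\int|\widehat\Phi(\delta\xi)|^2\,\widehat w(\ell\xi v)\,e^{-2\pi i\xi x}\,d\xi .$$
This kernel vanishes for $|v|>2\delta^{1/3}$. Otherwise two integrations by parts give $|\mathcal K|\lesssim\ell\delta^{-1}(1+|x|/\delta)^{-2}$. Summing over rectangles proves the lemma. ∎

## 3. Regular families of functions

### 3.1. The projection theorem

Let $\mathcal P_k$, $k\ge1$, be the space of real polynomials of degree at most $k$, with norm $\|\cdot\|_{[0,1]}$. Put $j^1_tP=P(t)$ and $j^2_tP=(P(t),P'(t))$. Fix $q\in\{1,2\}$. A *$\delta$-plate* is a set $\{P:j_t^qP\in Q\}$, where $t\in\delta\mathbb Z\cap[0,1]$ and $Q$ is a cube of the $\delta$-grid in $\mathbb R^q$.

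We use [GGW, Theorem 2.1] for the moment curve, which reads as follows.

> Let $0<\alpha<q$ and $\eta>0$. Let $\mu$ be a finite non-zero measure on a fixed ball of $\mathcal P_k$, with $\mu(B(P,u))\le Au^\alpha$ for all $P$ and all $u>0$. If each point of its support lies in $\gtrsim\delta^{\eta-1}$ members of a collection $\mathcal W$ of $\delta$-plates, then
> $$\#\mathcal W\gtrsim\|\mu\|A^{-1}\delta^{-1-\alpha+C_k\sqrt\eta}.$$

**Lemma 3.1.** *Let $0<\varepsilon<\alpha\le q$. There is $\eta=\eta(k,\varepsilon)>0$ with the following property. Suppose that $\mu$ is a finite measure on a fixed ball of $\mathcal P_k$, and that $\mu(B(P,u))\le Au^\alpha$ for all $P$ and all $u\ge\delta$. Then the pairs $(t,P)\in[0,1]\times\mathcal P_k$ with*
$$\mu\{P_1:|j^q_t(P-P_1)|\le\delta\}>A\delta^{\alpha-\varepsilon}$$
*form a set of $(dt\times\mu)$-measure $\lesssim\delta^\eta\|\mu\|$.*

*Proof.* Suppose that this set has measure greater than $\delta^\eta\|\mu\|$. Let $Z$ consist of those $P$ whose section has length at least $\delta^\eta/2$. Then $\mu(Z)\ge\delta^\eta\|\mu\|/2$.

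Convolve $\mu|_Z$ with normalised Lebesgue measure on a $\delta$-ball. The resulting measure satisfies the ball condition at all radii, with exponent $\alpha-\varepsilon/4$ and constant $O(A)$.

Let $\mathcal W$ consist of the plates whose $C$-fold thickening has $\mu$-mass greater than $A\delta^{\alpha-\varepsilon}$. For large $C$, each point of the new support lies in $\gtrsim\delta^{\eta-1}$ of them. For each $t$ the thickened plates have bounded overlap. Hence
$$\|\mu\|A^{-1}\delta^{-1-\alpha+\varepsilon/4+\eta+C_k\sqrt\eta}\lesssim\#\mathcal W\lesssim\|\mu\|A^{-1}\delta^{-1-\alpha+\varepsilon}.$$
If $\eta+C_k\sqrt\eta<\varepsilon/2$, this is impossible for small $\delta$. ∎

### 3.2. Position and velocity

Let $(\Omega,\mu)$ have mass at most $1$, and let $(f_\omega)_{\omega\in\Omega}$ be a measurable family of smooth real functions on $I=[0,1]$. Fix $M\geq1$ and $1<s\le s'$ such that
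$$g:=\min(s,2)-1-(s'-s)>0 .$$
We call the family *regular* if the following hold.

- **(R0)** For each $j\ge0$, the derivatives $f_\omega^{(j)}$ are uniformly bounded.
- **(R1)** For all $\omega$, all $u>0$ and all intervals $J\subset I$,
$$\mu\{\omega'\ne\omega:\|f_\omega-f_{\omega'}\|_J\le u\}\lesssim(u|J|^{-M})^s.$$
- **(R2)** For $0<u<1$, the set $\Omega$ has a measurable partition into $\lesssim u^{-s'}$ pieces, in each of which $\|f_\omega-f_{\omega'}\|_I\le u$.

The estimates below depend on the family only through the constants in this definition. For $G\subset I\times\Omega$ we write $G_t=\{\omega:(t,\omega)\in G\}$.

**Proposition 3.2.** *Fix $B\ge1$. There is $\eta>0$ such that the following holds for small $r$. If a regular family has all atoms of mass $\lesssim r^{Bs}$, then there is $G\subset I\times\Omega$, with complement of measure $\lesssim r^\eta$, such that*
$$\mu\{\omega\in G_t:(f_\omega(t),f'_\omega(t))\in R\}\lesssim r^{g/2}u$$
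*for every $t$, every $u\ge r^B$ and every $u\times r$ rectangle $R$.*

*Proof.* Put $\alpha=\min(s,2)$ and $\varepsilon=g/10$. Divide $I$ into equal intervals $J$ of length $\ell\asymp r^{\varepsilon/(Ms)}$. Fix $k\geq1$, independent of $r$, with $\ell^{k+1}=o(r^B)$.

Rescale one interval $J$ to $[0,1]$, and let $P_\omega\in\mathcal P_k$ be the Taylor polynomial of the rescaled $f_\omega$. The error is $o(r^B)$ in $C^1$, and rescaling only contracts velocities. It therefore suffices to prove the proposition for $(P_\omega)$.

By (R1) and the bound on atoms,
$$\mu\{\omega:\|P_\omega-P\|\le u\}\lesssim r^{-\varepsilon}u^s\qquad(P\in\mathcal P_k,\ u\ge r^B).\tag{3.1}$$
Take the partition in (R2) at scale $r$. Each piece $Q$ has diameter $O(r)$ in $\mathcal P_k$. Hence $\mu|_Q$ gives a ball of radius $u\ge r^B$ mass
$$\lesssim r^{-\varepsilon}\min(u,r)^s\le r^{s-1-\varepsilon}u.\tag{3.2}$$

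Let $C_1$ be a large constant. Call $(\tau,\omega)$ *good* if the following hold, where $Q$ is the piece containing $\omega$.

- (a) $\mu(Q)\ge r^{s'+\varepsilon}$.
- (b) $\mu\{\omega':|j^2_\tau(P_\omega-P_{\omega'})|\le C_1r\}\lesssim r^{\alpha-2\varepsilon}$.
- (c) $\mu\{\omega'\in Q:|P_\omega(\tau)-P_{\omega'}(\tau)|\le u\}\lesssim r^{s-1-2\varepsilon}u$ for all dyadic $u\in[r^B,2r]$.

Condition (a) fails on a set of measure $\lesssim r^\varepsilon$. Condition (b) fails on a set of measure $\lesssim r^\eta$, by (3.1) and Lemma 3.1 with $q=2$. For (c), apply Lemma 3.1 to each $\mu|_Q$, using (3.2), with $q=1$, exponent $1$ and loss $\varepsilon/B$. Summing over $Q$ and $u$ again gives $\lesssim r^\eta$, after decreasing $\eta$.

Now fix $\tau$ and $R$. By subdividing $R$ we may assume $u\le r$. Consider the pieces containing a good $\omega$ with $j^2_\tau P_\omega\in R$. For any one such $\omega$, all these pieces lie in the set in (b). By (a), there are $\lesssim r^{\alpha-s'-3\varepsilon}$ of them. By (c), each contributes $\lesssim r^{s-1-2\varepsilon}u$. The total is $\lesssim r^{g-5\varepsilon}u=r^{g/2}u$. ∎

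**Corollary 3.3.** *For a regular family with $\mu$ non-atomic, the distribution $\mu_t$ of $f_\omega(t)$ is absolutely continuous for almost every $t$.*

*Proof.* For small dyadic $\delta$, apply Proposition 3.2 with $r=\delta^{1/3}$ and $B=3$. Divide $I$ into intervals $J$ of length between $\delta^{2/3}/2$ and $\delta^{2/3}$. Choose $t_J\in J$ so that
$$\sum_J|J|\,\mu(\Omega\setminus G_{t_J})\lesssim r^\eta.\tag{3.3}$$
Let $\Gamma^J$ be the image of $\mu|_{G_{t_J}}$ under $\omega\mapsto(f_\omega(t_J),f_\omega'(t_J))$. On $J$, the function $f_\omega$ is within $O(\delta^{4/3})$ of its tangent line at $t_J$. Thus, for $t\in J$,
$$\|\Delta_\delta(\mu_t-\Gamma^J_{t-t_J})\|_1\lesssim\mu(\Omega\setminus G_{t_J})+\delta^{1/3}.$$
The supports are uniformly bounded, so $\|\Delta_\delta\Gamma^J_\tau\|_1\lesssim\|\Delta_\delta\Gamma^J_\tau\|_2+\delta$. Lemma 2.1 and Cauchy–Schwarz give
$$\int_I\|\Delta_\delta\mu_t\|_1\,dt\lesssim r^\eta+r+r^{g/4}.$$
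This is summable over dyadic $\delta$. ∎

## 4. Proof of Theorem A

Put $f_\omega(t)=\pi_t(\omega)$. Locally in $t$, the maps $\varphi_{i,t}$ extend to uniform holomorphic contractions of a convex complex neighbourhood of $K$. So the $f_\omega$ are holomorphic and uniformly bounded on a common complex neighbourhood of each parameter, and they depend continuously on $\omega$. In particular,
$$\mathcal D=\{f_\omega-f_{\omega'}:\omega_1\ne\omega'_1\}$$
is a compact family of non-zero analytic functions.

**Reduction to $d=1$.** By compactness there are finitely many points of $U$ such that no $D\in\mathcal D$ vanishes at all of them. This property survives small perturbations of the points. Given $t_0\in U$, choose a polynomial curve $\gamma:[0,1]\to U$ that starts at $t_0$ and passes very close to these points. Then the family is non-degenerate along $\gamma+v$ for every $v$ in a small ball $B_0$ about the origin.

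Suppose that a Borel set $N$ has null preimage under each of these curves. By Fubini, $N\cap(\gamma(\tau)+B_0)$ is null for almost every $\tau$. Hence $N$ is null near $t_0$. We may therefore assume $d=1$.

**Finite order of vanishing.** Let $I\subset U$ be a compact interval. Each $D\in\mathcal D$ has a non-zero derivative of some order at each point. As in [Ho], compactness gives $M\ge1$ with $\max_{0\le j\le M}|D^{(j)}(t)|\gtrsim1$ on $\mathcal D\times I$. Taylor's theorem and the equivalence of norms on $\mathcal P_M$ then give
$$\|D\|_J\gtrsim|J|^M\qquad(D\in\mathcal D)\tag{4.1}$$
for all short intervals $J\subset I$, and hence for all intervals $J\subset I$.

**Regularity.** Fix $t_0\in U_+$ and write $\chi=\chi(t_0)$. Choose $\varepsilon>0$ so small that
$$s=\frac{h-\varepsilon}{\chi+2\varepsilon},\qquad s'=\frac{h+\varepsilon}{\chi-2\varepsilon}$$
satisfy $1<s\le s'$ and $g>0$. Choose an interval $I$ around $t_0$ on which $\log|\varphi'_{i,t}(\pi_t\omega)|$ varies by at most $\varepsilon$, for all $i$ and $\omega$. Rescale $I$ to $[0,1]$.

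Let $\Sigma_C$ be the set of sequences all of whose prefixes $a$ satisfy
$$\begin{aligned}C^{-1}e^{-|a|(h+\varepsilon)}&\le m[a]\le Ce^{-|a|(h-\varepsilon)},\\ C^{-1}e^{-|a|(\chi+2\varepsilon)}&\le|\varphi'_{a,t}(x)|\le Ce^{-|a|(\chi-2\varepsilon)}\qquad(t\in I,\ x\in K).\end{aligned}\tag{4.2}$$
By the Shannon–McMillan–Breiman theorem, the ergodic theorem and bounded distortion, $m(\Sigma_C)\to1$ as $C\to\infty$.

We check that $(f_\omega)_{\omega\in\Sigma_C}$ is regular for $m|_{\Sigma_C}$. Condition (R0) follows from Cauchy's estimates.

If $\omega\in\Sigma_C$ and $\omega'\ne\omega$ have longest common prefix $a$, then (4.1), (4.2) and the mean value theorem give
$$\|f_\omega-f_{\omega'}\|_J\gtrsim e^{-|a|(\chi+2\varepsilon)}|J|^M.$$
Take the shortest such $a$ that occurs for the set in (R1). That set lies in $[a]$, and $m[a]\lesssim e^{-|a|(h-\varepsilon)}\lesssim(u|J|^{-M})^s$. This proves (R1).

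For (R2), partition $\Sigma_C$ by prefixes of length $j$. There are $\lesssim e^{j(h+\varepsilon)}$ pieces, each of diameter $\lesssim e^{-j(\chi-2\varepsilon)}$.

Since $h>0$, the ergodic measure $m$ is non-atomic. Apply Corollary 3.3 and let $C\to\infty$ through the integers. It follows that $\nu_t$ is absolutely continuous for almost every $t\in I$. Countably many such intervals cover $U_+$.

Finally, if the similarity dimension at $t$ exceeds $1$, the variational principle gives an ergodic $m$ with $h>\chi(t)$. This inequality is open in $t$, so countably many measures suffice for all such parameters. This proves the last assertion. ∎

## 5. Proof of Theorem B

Theorem B needs separation at the exact scale $c_0^n$, so we must remove the small power lost in Lemma 3.1. We count collisions at a coarser scale and then shrink the scale, using the following lemma.

**Lemma 5.1.** *Let $Z_i\subset Y_i\subset[0,1]$ be finitely many measurable sets. Suppose that each $Y_i$ is a finite union of disjoint closed intervals, in each of which $Z_i$ has relative measure at most $\theta$. Let $E=\{\sum_i1_{Y_i}>N\}$. Then*
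$$\Big|\bigcup_iZ_i\Big|\le4|E|+2\theta N.$$

*Proof.* Consider the intervals $Y$ with $|Y\cap E|>|Y|/2$. Some subfamily with overlap at most two has the same union, so this union has measure at most $4|E|$. Every other interval $Y$ of $Y_i$ satisfies $|Z_i\cap Y|\le2\theta|Y\setminus E|$. These terms sum to at most $2\theta N$. ∎

### 5.1. Tangential collisions are rare

**Proposition 5.2.** *Consider finite regular families, with fixed constants, in which every point has mass $\asymp\delta$. Fix a sufficiently small $b>0$ and put $r=\delta^b$. There is $G'\subset I\times\Omega$, whose complement has measure $o(1)$ as $\delta\to0$, such that for no $t$ do two distinct $\omega,\omega'\in G'_t$ satisfy*
$$|f_\omega(t)-f_{\omega'}(t)|\le\delta\quad\text{and}\quad|f'_\omega(t)-f'_{\omega'}(t)|\le r .$$

*Proof.* Put $\rho=\delta r^{-g/2}$. Since $s>1$, for small $b$ we have $bs\le1$ and
$$\delta^{(s-1)/s}r^{-Ms}\le r^{g/2},\qquad(\rho r^{-M})^s=o(\delta).\tag{5.1}$$
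Apply Proposition 3.2 with $B=1/(bs)$, so that $r^B=\delta^{1/s}$. Divide $I$ into equal intervals $J$ of length $\asymp r$, and choose $t_J\in J$ satisfying (3.3).

Fix $J$. For $j\in\mathbb Z$ define the class
$$\Omega_j=\{\omega\in G_{t_J}:|f'_\omega(t_J)-jr|\le C_2r\}.$$
The classes have bounded overlap. If $C_2$ is large, then by (R0) any two elements of $G_{t_J}$ whose derivatives differ by at most $r$ somewhere in $J$ lie in a common class.

Fix $k\geq1$ with $r^{k+1}=o(\delta)$. Rescale $J$ to $[0,1]$ and replace $f_\omega$ by its Taylor polynomial $P_\omega\in\mathcal P_k$, with error $o(\delta)$. We claim that
$$\mu\{\omega\in\Omega_j:\|P_\omega-P\|\le u\}\lesssim r^{g/2}u\qquad(P\in\mathcal P_k,\ u\ge\rho).\tag{5.2}$$
For $u\ge\delta^{1/s}$, this follows from Proposition 3.2 at $t_J$. For $\rho\le u\le\delta^{1/s}$, condition (R1) bounds the mass by $O(\delta+(ur^{-M})^s)$. This is $O(r^{g/2}u)$, by the definition of $\rho$ and (5.1).

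The second part of (5.1), together with (R1), also shows that
$$\|P_\omega-P_{\omega'}\|>\rho\qquad(\omega\ne\omega').\tag{5.3}$$

Put $\varepsilon=bg/(4k)$. Apply Lemma 3.1 to $\Omega_j$ at scale $\rho$, with $q=\alpha=1$. Since $r^{g/2}\rho=\delta$, we obtain sets $E_\omega\subset[0,1]$ with
$$\sum_{\omega\in\Omega_j}\mu(\omega)|E_\omega|\lesssim\rho^\eta\mu(\Omega_j),$$
such that for $\tau\notin E_\omega$ only $O(\delta^{-\varepsilon})$ elements $\omega'\in\Omega_j$ satisfy $|P_\omega(\tau)-P_{\omega'}(\tau)|\le\rho$.

Fix $\omega\in\Omega_j$. For $\omega'\in\Omega_j\setminus\{\omega\}$, let
$$Y_{\omega'}=\{|P_\omega-P_{\omega'}|\le\rho\},\qquad Z_{\omega'}=\{|P_\omega-P_{\omega'}|\le2\delta\}.$$
By (5.3), $|P_\omega-P_{\omega'}|$ attains the value $\rho$ on every component of $Y_{\omega'}$. The Remez inequality says that $\|P\|_Y\le(4|Y|/|Z|)^k\|P\|_Z$ for $P\in\mathcal P_k$ and a subset $Z$ of an interval $Y$. So in each component, $Z_{\omega'}$ has relative measure $\lesssim(\delta/\rho)^{1/k}=\delta^{2\varepsilon}$. Lemma 5.1 gives
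$$\Big|\bigcup_{\omega'}Z_{\omega'}\Big|\lesssim|E_\omega|+\delta^\varepsilon .$$

For every $\omega$ and every class containing it, remove this set of parameters, rescaled back to $J$, from $J\times G_{t_J}$. Let $G'$ be the union over $J$ of what remains. ∎

### 5.2. Separation at the optimal scale

Let $d=1$ and let $I$ be an interval as in Section 4. Put $\delta_n=c_0^n$ and $f_a=f_{a\zeta}$. The cylinders of $L_n$ are disjoint and have total mass $1$. For large $n$, their masses lie in $(c_0\delta_n,\delta_n]$.

For $0<\sigma<1$, let $e_n(t,\sigma)$ be the least total mass of words that must be deleted from $L_n$ so that the remaining points $f_a(t)$ are pairwise more than $\sigma\delta_n$ apart.

**Proposition 5.3.** $\displaystyle\lim_{\sigma\to0}\limsup_{n\to\infty}\int_Ie_n(t,\sigma)\,dt=0$.

*Proof.* Fix $C$, and let $\Omega=\{a\in L_n:[a]\cap\Sigma_C\ne\emptyset\}$, with weights $m[a]$. No word of $\Omega$ is a prefix of another, and all their prefixes satisfy (4.2). So the argument of Section 4 shows that $(f_a)_{a\in\Omega}$ is regular, uniformly in $n$. In (R2), words shorter than $j$ form singleton pieces.

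Write $\delta=\delta_n$ and apply Proposition 5.2, taking $3b<1/s'$. By (4.2), the sets $\pi_t[a]$ with $a\in\Omega$ have diameter $\lesssim\delta^{1/s'}=o(r^3)$.

It remains to bound the transverse collisions. Fix $a\in\Omega$. For $a'\in\Omega\setminus\{a\}$, put $D=f_a-f_{a'}$ and
$$Z_{a'}=\{t:|D(t)|\le\sigma\delta,\ |D'(t)|>r\}.$$
Let $Y_{a'}$ be the union of the components of $\{|D|\le r^3\}$ that meet $Z_{a'}$.

Since $D''$ is bounded, $D'$ stays within a factor $2$ of $D'(t)$ up to distance $cr$ from any $t\in Z_{a'}$. Over this distance $D$ changes by $\gtrsim r^2$, which is much more than $r^3$. So on each component of $Y_{a'}$, the function $D$ is monotone, its derivative is constant up to a factor $4$, and $|D|$ attains $r^3$. Therefore $Z_{a'}$ has relative measure $O(\sigma\delta r^{-3})$ in each component.

Let $\Lambda$ be large. If $t$ lies in more than $\Lambda r^3/\delta$ of the sets $Y_{a'}$, then
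$$\nu_t(B(\pi_t\omega,3r^3))\ge c_0\Lambda r^3\quad\text{for all }\omega\in[a].$$
In that case the Hardy–Littlewood maximal function satisfies $\mathcal M\nu_t\ge c_0\Lambda/6$ on $\pi_t[a]$.

For each $t$, delete the words outside $\Omega$, those outside $G'_t$, and those having a transverse collision. The remaining points are more than $\sigma\delta$ apart. Applying Lemma 5.1 and summing over $a$, we get
$$\limsup_n\int_Ie_n(t,\sigma)\,dt\le m(\Sigma\setminus\Sigma_C)+4\int_I\nu_t\{\mathcal M\nu_t\ge c_0\Lambda/6\}\,dt+O(\sigma\Lambda).$$
The function $\mathcal M\nu_t$ is finite Lebesgue almost everywhere. By Theorem A and dominated convergence, the middle term tends to $0$ as $\Lambda\to\infty$. Let $\sigma\to0$, then $\Lambda\to\infty$, then $C\to\infty$. ∎

### 5.3. From separation to approximation

The next lemma is a local version of Baker's argument in [Ba, §3].

**Lemma 5.4.** *Suppose that $\nu_t$ is absolutely continuous, that $\sum\psi(n)=\infty$, and that for some $\sigma$*
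$$\liminf_{Q\to\infty}\frac{\sum_{n\le Q}\psi(n)e_n(t,\sigma)}{\sum_{n\le Q}\psi(n)}\le\varepsilon.\tag{5.4}$$
*Then $\nu_t(W_t(\psi))\ge1-\varepsilon$.*

*Proof.* Let $S_n\subset L_n$ be an optimal separated set. Let $\nu^{(n)}$ put mass $m[a]$ at $f_a(t)$ for each $a\in S_n$. With $L_n$ in place of $S_n$, these measures converge weakly to $\nu_t$. So a subsequence of the $\psi$-weighted averages of the $\nu^{(n)}$ converges to a measure $\nu'\le\nu_t$ of mass at least $1-\varepsilon$.

Let $B$ be a bounded open interval with $\nu'(B)>0$. Let $E_n$ be the union of the disjoint intervals of length $c_0\sigma\psi(n)\delta_n$ centred at the points $f_a(t)\in B$, $a\in S_n$. For large $n$ and $n'\ge n$, separation gives
$$|E_n|\asymp\psi(n)\nu^{(n)}(B)$$
and
$$|E_n\cap E_{n'}|\lesssim\frac{|B|}{\delta_n}\Big(\frac{\psi(n)\delta_n}{\delta_{n'}}+1\Big)\psi(n')\delta_{n'}=|B|\big(\psi(n)+c_0^{n'-n}\big)\psi(n').$$
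The constants do not depend on $B$. The Kochen–Stone inequality now yields
$$|W_t(\psi)\cap B|\ge\limsup_{Q\to\infty}\frac{(\sum_{n\le Q}|E_n|)^2}{\sum_{n,n'\le Q}|E_n\cap E_{n'}|}\gtrsim\frac{\nu'(B)^2}{|B|}.$$
Hence $W_t(\psi)$ has positive lower density at $\nu'$-almost every point. Since $\nu'$ is absolutely continuous, the Lebesgue density theorem shows that $W_t(\psi)$ has full $\nu'$-measure. ∎

*Proof of Theorem B.* Fix $\psi$ with divergent sum. By Proposition 5.3 and Fatou's lemma, almost every $t\in U_+$ has the following property: for every $\varepsilon>0$ there is $\sigma$ for which (5.4) holds. This is a Borel condition on $t$, so the reduction in Section 4 extends the statement to all $d$. Lemma 5.4 proves (1).

For (2), use the same property with $\psi\equiv1$. For almost every $t\in U_+$ and every $\varepsilon>0$, there is then $\sigma$ such that $B=\{n:e_n(t,\sigma)\le\varepsilon\}$ has upper density greater than $1-\varepsilon$. Given $\psi\in H$, apply Lemma 5.4 to $\psi1_B$ and let $\varepsilon\to0$.

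For (3) we use the argument of [MS]. Let $P$ be the set where the density of $\nu_t$ is positive. Since $\nu_t\ge m[a]\,(\varphi_{a,t})_*\nu_t$, we have $\varphi_{a,t}(P)\subset P$ up to null sets. By bounded distortion, $P$ has positive lower density at every point of the attractor. So $P$ contains Lebesgue almost all of the attractor. ∎

*Proof of the Corollary.* Take the maps $\lambda x\pm1$, the uniform Bernoulli measure and $c_0=1/2$. Distinct sequences give distinct power series in $\lambda$, so the family is non-degenerate, and $U_+=(1/2,1)$. Moving the base point to $0$ translates all points of level $n$ by the same amount, which tends to zero. This leaves $e_n$ and the proof of Lemma 5.4 unchanged. ∎

## 6. Proof of Theorem C

This section uses only Section 2, and its notation is otherwise independent.

### 6.1. Two supermartingales

Write $E=2\cos\theta$ with $0<\theta<\pi$, and put $\varepsilon=\lambda/\sin\theta$. On $I_\lambda$, for $C_*\ge1$,
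$$\varepsilon^2\le\eta:=\frac{\varepsilon^2}{|\sin2\theta|}=\frac{\lambda^2}{|E|(1-E^2/4)^{3/2}}\lesssim\frac1{C_*}.$$

Let $w$ be a non-zero real solution of $H_\lambda w=Ew$ with deterministic $w_0,w_1$, and let $v\in\mathbb R$. We use the Figotin–Pastur variables [PF], with one extra coordinate $Y_n$:
$$z_n=w_{n+1}-e^{-i\theta}w_n,\quad X_n=|z_n|^2,\quad\phi_n=\arg(e^{i\theta}z_n),\quad Y_n=\lambda^2\Big(v-\sum_{j=1}^nw_j^2\Big).$$
We have $z_{n+1}=e^{i\theta}z_n-\lambda V_{n+1}w_{n+1}$ and $w_{n+1}\sin\theta=\sqrt{X_n}\sin\phi_n$. So one step, with $V=V_{n+1}$, is
$$\begin{aligned}X^+&=X(1-\varepsilon V\sin2\phi+\varepsilon^2V^2\sin^2\phi),\\ Y^+&=Y-\varepsilon^2X\sin^2\phi,\\ \phi^+&=\phi+\theta+\varepsilon V\sin^2\phi+O(\varepsilon^2).\end{aligned}\tag{6.1}$$
In particular $X_{n+1}\asymp X_n$. Put
$$D_1=X\partial_X,\qquad D_2=X\partial_Y,\qquad\mathcal L=\tfrac14(D_1^2+D_1)-\tfrac12D_2 .$$

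**Lemma 6.1.** *Let $F>0$ be smooth on $(0,\infty)\times\mathbb R$, with $\mathcal LF\le-cF$ for some $c>0$. Suppose that every product of at most four of the $D_i$, applied to $F$, is $O(F)$. If $C_*$ is large in terms of $F$ and $\|V\|_\infty$, then for $n\ge j\ge0$,*
$$\mathbb E[F(X_n,Y_n)\mid V_1,\dots,V_j]\le3e^{-c\lambda^2(n-j)/4}F(X_j,Y_j).$$

*Proof.* By Taylor's theorem,
$$\mathbb EF(X^+,Y^+)=F+\varepsilon^2\Big[(XF_X-XF_Y)\sin^2\phi+\tfrac12X^2F_{XX}\sin^22\phi\Big]+O(\varepsilon^3F).$$
The bracket equals $\mathcal LF+\sum_{l=\pm2,\pm4}b_le^{il\phi}$, where the $b_l$ are linear combinations of $D_1F$, $D_1^2F$ and $D_2F$. Define the real function
$$R=\varepsilon^2\sum_{l=\pm2,\pm4}\frac{b_le^{il\phi}}{1-e^{il\theta}}.$$
Both $R$ and its derivatives of order at most two in $D_1,D_2,\partial_\phi$ are $O(\eta F)$. Since $\mathbb EV=0$, (6.1) gives
$$\begin{aligned}\mathbb ER(X^+,Y^+,\phi^+)&=R(X,Y,\phi+\theta)+O(\eta\varepsilon^2F)\\&=R-\varepsilon^2\sum_lb_le^{il\phi}+O(\eta\varepsilon^2F).\end{aligned}$$
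The oscillating terms cancel. So the expected increment of $F+R$ is $\varepsilon^2\mathcal LF+O((\varepsilon+\eta)\varepsilon^2F)$. For small $\eta$ we have $|R|\le F/2$, and this increment is at most $-\frac c4\varepsilon^2(F+R)$. Iterate, using $\varepsilon\ge\lambda$. ∎

We apply the lemma to two functions. The first is
$$F_1=X^{-\beta}\quad(0<\beta<1),\qquad\mathcal LF_1=-\tfrac14\beta(1-\beta)F_1.$$
It gives exponents just below $1$, as in [Bo1, HV]. The second takes us above $1$.

**Lemma 6.2.** *There are absolute constants $a\in(0,1)$ and $\gamma\in(1,2)$ such that*
$$F_2=X^{-\gamma}\big(1+(Y/X-1)^2\big)^{-a/2}$$
*satisfies the hypotheses of Lemma 6.1.*

*Proof.* Put $y=Y/X$ and $f(y)=\frac12\log(1+(y-1)^2)$, so that $F_2=X^{-\gamma}e^{-af}$. On the factor depending on $y$, the operators $D_1$ and $D_2$ act as $-\gamma-y\partial_y$ and $\partial_y$. The derivative bounds follow, and
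$$\frac{4\mathcal LF_2}{F_2}=-a\big[y^2f''+2(y-1)f'\big]+a^2(yf')^2+(\gamma-1)(\gamma-2ayf').$$
With $\xi=y-1$, the bracket equals
$$\frac{\xi^2(\xi-1)^2+(\xi+1)^2}{(1+\xi^2)^2}.$$
This is positive and tends to $1$ at infinity, so it has a positive lower bound. Also $yf'$ is bounded. Choose first $a$ and then $\gamma-1$ small enough. ∎

Now fix
$$\kappa=\frac{\gamma-1}{30},\qquad\beta=1-\frac{\kappa}{4q},$$
and choose $C_*$ so that Lemma 6.1 applies to $F_1$ and $F_2$. From now on, constants may depend on $\lambda$, $q$ and $\|V\|_\infty$. They do not depend on $E\in I_\lambda$, or on $x$, $v$ and $\delta$.

### 6.2. The Furstenberg measure

Let $p$ and $w^x$ be the solutions with initial values $(0,1)$ and $(1,-x)$. Then $w^x=w^0-xp$, and the Wronskian of $w^x$ and $p$ is $1$.

For any two real solutions $w,\tilde w$ with Wronskian $\pm1$, we have
$$\Big|\frac{z_n(\tilde w)}{z_n(w)}-\frac{z_{n-1}(\tilde w)}{z_{n-1}(w)}\Big|+\Big|\operatorname{Im}\frac{z_n(\tilde w)}{z_n(w)}\Big|\lesssim\frac1{X_n(w)}.\tag{6.2}$$
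Indeed, over a common denominator each numerator is a bounded multiple of the Wronskian.

All our solutions have $X_0\ge\sin^2\theta$. So Lemma 6.1 gives
$$\mathbb E\Big(\sum_{n\ge j}X_n(w)^{-1}\Big)^\beta\le\sum_{n\geq j}\mathbb EX_n(w)^{-\beta}\lesssim e^{-cj}\qquad(w=p\text{ or }w^x).\tag{6.3}$$
Hence $\zeta_n=z_n(w^0)/z_n(p)$ converges almost surely to a real limit $m(E)$. We have $\zeta_n=(\lambda V_1-E-\tilde\zeta_{n-1})^{-1}$, where $\tilde\zeta$ refers to the shifted potential. So the law $\nu_E$ of $m(E)$ is the Furstenberg measure.

Since $1/(\zeta_n-x)=z_n(p)/z_n(w^x)$, estimate (6.2) gives
$$|m(E)-x|^{-1}\lesssim1+\sum_nX_n(w^x)^{-1}.$$
By (6.3), $\sup_x\mathbb E|m(E)-x|^{-\beta}\lesssim1$. Thus intervals of length $\delta$ have $\nu_E$-mass $\lesssim\delta^\beta$, and
$$\|\Delta_\delta\nu_E\|_\infty\lesssim\delta^{\beta-1}.\tag{6.4}$$

### 6.3. Position and velocity

For small dyadic $\delta$, put $r=\delta^{1/3}$ and $L=\lceil(\log\delta)^2\rceil$. Let $H_L$ be the restriction of $H_\lambda$ to $[1,L]$, and let
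$$m_L(E)=\langle e_1,(H_L-E)^{-1}e_1\rangle .$$
The solution $u=w^{m_L(E)}$ has $u_{L+1}=0$, and the standard Green's function formulas give
$$(H_L-E)^{-1}(i,j)=-p_iu_j\ \ (i\le j),\qquad m_L'(E)=\sum_{j=1}^Lu_j^2,\qquad u_Lp_{L+1}=1.\tag{6.5}$$

Let $G(E)$ be the event that
$$\operatorname{dist}(E,\operatorname{spec}H_L)\ge\delta^\kappa\qquad\text{and}\qquad\sum_{n\ge L-1}X_n(p)^{-1}\le\delta^6 .$$
Since $H_L$ has $L$ eigenvalues, (6.3) and Fubini give
$$\int_{I_\lambda}\mathbb P(G(E)^c)\,dE\lesssim L\delta^\kappa.\tag{6.6}$$

On $G(E)$ we have $|p_iu_j|\le\delta^{-\kappa}$ for $1\le i\le j\le L$. In particular $|u_j|\le\delta^{-\kappa}$. As $m_L=w^0_{L+1}/p_{L+1}$, the Wronskian identity gives $|m_L-\zeta_L|=|u_L|X_L(p)^{-1/2}$. Together with (6.2), this yields
$$|m_L(E)-m(E)|\lesssim\delta^2\quad\text{on }G(E).\tag{6.7}$$

**Proposition 6.3.** *For all $E\in I_\lambda$ and $x,v\in\mathbb R$,*
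$$\mathbb P\big(G(E),\ |m_L(E)-x|\le\delta,\ |m_L'(E)-v|\le r\big)\lesssim\delta^{1+\kappa}.$$

*Proof.* Let $X_n,Y_n$ be the variables for $w=w^x$ and this $v$. Suppose that the event occurs.

Let $\tau$ be the first positive index with $|p_\tau|\ge\delta^{-1/2}$. The definition of $G(E)$ ensures that $\tau\le L$. By (6.5), $|u_j|\le\delta^{1/2-\kappa}$ for $\tau\le j\le L+1$. Since $w=u+(m_L-x)p$, we also have $w_j=u_j+O(\delta^{1/2})$ for $0\le j\le\tau+1$. Using the formula for $m_L'$, we conclude that
$$X_\tau\lesssim\delta^{1-2\kappa},\qquad|Y_\tau|\lesssim r+L\delta^{1/2-\kappa}\lesssim r .$$

Let $n$ be the last index before $\tau$ with $X_n\ge r$. It exists because $X_0\gtrsim1$. Then $X_n\asymp r$, and $X_j\lesssim r$ for $n\le j\le\tau$. By (6.1), $|Y_n|\lesssim Lr$.

Thus the event implies that, for some $0\le n<\tau\le L$,
$$F_2(X_n,Y_n)\gtrsim L^{-1}r^{-\gamma},\qquad X_n\ge r,\qquad X_\tau\lesssim\delta^{1-2\kappa}.$$
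Now fix deterministic $n$ and $\tau$. By Lemma 6.1 for $F_2$, the first inequality has probability $\lesssim Lr^\gamma$. By Lemma 6.1 for $F_1$, given $V_1,\dots,V_n$ with $X_n\ge r$, the last inequality has probability $\lesssim(\delta^{1-2\kappa}/r)^\beta$.

Summing over $n$ and $\tau$ gives the bound $O(L^3\delta^{\gamma/3+\beta(2/3-2\kappa)})$. Since $\gamma=1+30\kappa$ and $\beta\ge1-\kappa/4$, the exponent is at least $1+7\kappa$. ∎

### 6.4. The $L^2$ estimate

Divide $I_\lambda$ into intervals $J$ of length between $\delta^{2/3}/2$ and $\delta^{2/3}$. Choose $E_J\in J$ at which $\mathbb P(G(E)^c)$ is at most its average over $J$. Let $\Gamma^J$ be the image of $\mathbb P|_{G(E_J)}$ under $(m_L(E_J),m_L'(E_J))$. For $E\in J$, put $\tilde\nu_E=\Gamma^J_{E-E_J}$. Proposition 6.3 and Lemma 2.1 give
$$\int_{I_\lambda}\|\Delta_\delta\tilde\nu_E\|_2^2\,dE\lesssim\delta^\kappa .$$

On $G(E_J)$ we have $|m_L''|\lesssim\delta^{-3\kappa}$ throughout $J$. So on $J$, the function $m_L$ differs from its tangent line at $E_J$ by $O(\delta^{4/3-3\kappa})=O(\delta^{1+\kappa})$. By (6.6) and (6.7),
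$$\int_{I_\lambda}\|\Delta_\delta(\nu_E-\tilde\nu_E)\|_1\,dE\lesssim L\delta^\kappa .$$

Combine these two bounds with (6.4) and the pointwise inequality $A^2\le B^2+2|A||A-B|$. We obtain
$$\int_{I_\lambda}\|\Delta_\delta\nu_E\|_2^2\,dE\lesssim\delta^\kappa+L\delta^{\kappa+\beta-1}\lesssim\delta^{\kappa/2}.$$
Estimate (6.4) also gives $\|\Delta_\delta\nu_E\|_2^2\lesssim\delta^{\beta-1}$. Therefore
$$\int_{I_\lambda}\|\Delta_\delta\nu_E\|_2^{2q}\,dE\lesssim\delta^{\kappa/2-(q-1)(1-\beta)}\le\delta^{\kappa/4}.$$

By Plancherel, $\|\widehat{\nu_E}\|_2^2\lesssim1+\sum_\delta\|\Delta_\delta\nu_E\|_2^2$. Hence $\nu_E$ has an $L^2$ density $d_E$ for almost every $E\in I_\lambda$, and the function $E\mapsto\|d_E\|_2^2$ belongs to $L^q(I_\lambda)$.

### 6.5. The density of states

It remains to show that $dN\le\|d_E\|_2^2\,dE$ on $I_\lambda$.

Let $m_L^-$ and $m^-$ be the independent copies of $m_L$ and $m$ built from $V_{-1},V_{-2},\dots$. For $y>0$ and $\operatorname{Im}z>0$, put
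$$S_{L,y}(z)=\big(\lambda V_0-z-m_L(z)-m_L^-(z)-iy\big)^{-1}.$$
This is a Herglotz function, bounded by $1/y$ and asymptotic to $-1/z$. So it is the Stieltjes transform of the probability measure with density
$$P_y\big(\lambda V_0-E-m_L(E)-m_L^-(E)\big),$$
where $P_y$ is the Poisson kernel.

Let first $L\to\infty$ and then $y\to0$. By the Schur complement formula, $\mathbb ES_{L,y}(z)$ converges to the Stieltjes transform of $dN$. So the expectations of these measures converge weakly to $dN$.

By (6.6) and (6.7), $m_L\to m$ in measure with respect to $dE\times\mathbb P$ on $I_\lambda$, along our sequence of $L$. Thus, for continuous $f\ge0$ with compact support in $I_\lambda$,
$$\int f\,dN=\lim_{y\to0}\int f(E)\,\mathbb E\big[(P_y*d_E*d_E)(\lambda V_0-E)\big]\,dE\le\int f(E)\,\|d_E\|_2^2\,dE .$$
The last step uses $\|d_E*d_E\|_\infty\le\|d_E\|_2^2$. This proves Theorem C. ∎
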